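\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Power savings in the computation of Weil sums]{Power savings in the classical and quantum computation of Weil sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a multiplicative character modulo a prime $p$, and let $f$ be a Laurent polynomial of bounded degree over $\F_p$. Using the units of a class field tower, we show that
\[
S(f,\chi)=\sum_{x\in\F_p^\times}\chi(x)e(f(x)/p)
\]
can be computed to $B$ bits in deterministic time $O(p^{1-\delta}B^{O(1)})$ for some $\delta>0$. The same holds for incomplete sums, and the points of a modular hyperbola in a box can be counted exactly in time $O(p^{1-\delta})$. On a quantum computer with coherent access to classical memory, we estimate $S(f,\chi)/\sqrt p$ to within $p^{-\delta}$ in time $O(p^{1/2-\delta})$.
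\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime and write $e(x)=\exp(2\pi ix)$. To a multiplicative character $\chi$ modulo $p$ and a Laurent polynomial
\begin{equation}\label{f}
f(x)=\sum_{0<|k|\le d}a_kx^k,\qquad a_k\in\F_p,
\end{equation}
one attaches the Weil sum
\[
S(f,\chi)=\sum_{x\in\F_p^\times}\chi(x)\,e\left(\frac{f(x)}p\right).
\]
The sums of Gauss, Kloosterman, Sali\'e and Birch are special cases. For $f\ne0$ and $p>d$, Weil's theorem gives $|S(f,\chi)|\le 2d\sqrt p$. We are concerned with finding the value. Adding the terms one at a time produces $B$ bits of it in time $p(B\log p)^{O(1)}$. Our first result lowers the exponent of $p$.

\begin{theorem}\label{main}
For every $d\ge1$ there exist $\delta>0$ and a deterministic algorithm which, given $p$, $\chi$, a Laurent polynomial \eqref{f} and an integer $B\ge1$, computes $S(f,\chi)$ with error at most $2^{-B}$ in time
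\[
O_d\big(p^{1-\delta}B^{O(1)}\big).
\]
\end{theorem}

Time means bit operations on a random access machine, and it includes all precomputation. The character is specified by a primitive root $g$ and an integer $j$ with $\chi(g)=e(j/(p-1))$. Since Theorem \ref{main} allows any precision, it leads to exact counts.

\begin{theorem}\label{box}
After decreasing $\delta$, Theorem \ref{main} holds for the incomplete sums
\[
\sum_{\substack{x\in I,\ y\in J\\ xy=a}}\chi(x)\,e\left(\frac{f(x)}p\right),
\]
where $a\in\F_p^\times$ and $I,J$ are any sets of consecutive residues modulo $p$. In particular, the number of solutions of $xy\equiv a\pmod p$ in a given box can be found exactly in deterministic time $O(p^{1-\delta})$.
\end{theorem}

For quantum computers the benchmark is $p^{1/2}$, the cost of finding $S(f,\chi)/\sqrt p$ to constant accuracy by amplitude estimation. We lower this exponent too, in the model where a classical table can be read in superposition at polylogarithmic cost (QRAM).

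\begin{theorem}\label{quantum}
For every $d\ge1$ there exist $\delta>0$ and a quantum algorithm with QRAM which, given $p$, $\chi$ and a non-zero Laurent polynomial \eqref{f}, runs in time $O_d(p^{1/2-\delta})$ and with probability at least $2/3$ finds $S(f,\chi)/\sqrt p$ with error at most $p^{-\delta}$.
\end{theorem}

In small characteristic, exponential sums can be computed quickly by $p$-adic methods such as that of Lauder and Wan \cite{LW}, but the cost grows at least linearly with the characteristic. Over prime fields, fast algorithms are known for special sums. Hiary \cite{H} evaluates incomplete quadratic sums in polylogarithmic time, and van Dam and Seroussi \cite{vDS} estimate Gauss sums in quantum polynomial time. The problem of going beyond such cases is raised by Shparlinski \cite[Problem 3.45]{Sh} and Childs \cite[\S8.1]{C}, and it bears on the hidden nonlinear structures of \cite{CSV}. The closest earlier work is that of Bruin \cite{Br}, who estimates a normalized twisted Kloosterman sum to within $\epsilon$ in quantum time $p^{1/2}\epsilon^{-1}(\log p)^{O(1)}$. His algorithm needs no QRAM. We have found no power saving in the literature for the general sum $S(f,\chi)$ in either model.

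We split the sum into many short sums, which are values of a few polynomials, and evaluate these with the help of common tables. Such sharing of work, in the manner of the Four Russians, usually saves a logarithm. To save a power we need a set $U\subset\F_p^\times$ of size $p^{\delta}$ on which all the functions $t\mapsto t^k$, $|k|\le d$, take values in a set with strong additive structure. We obtain it by reducing the small units of a totally real field of degree about $\delta\log p$ and bounded root discriminant. The abundance of such units is the idea behind the counterexample of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} to the sum-product conjecture, which followed OpenAI's disproof of the unit distance conjecture (see \cite{A}). In our setting the field must depend on $p$, and the algorithm must find it.

The other ingredient is a method for evaluating a polynomial in many variables at many points. We use the reduction to small primes due to Kedlaya and Umans \cite{KU}, and the idea of interpolating with derivatives from \cite{BGKM,BGGKU}. The theorems of those papers concern exponents in a box. Our exponents lie in a ball of a high-dimensional lattice, and the box in which we can enclose them has far more than $p$ points. We give a recursion which needs a bound for the covering radius of the dual lattice instead.

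Our values of $\delta$ are effective but extremely small, so the algorithms are not practical. We do not treat phases with three or more poles, and the existence of a polynomial time algorithm remains open.

\section{Sketch}
Suppose that $\F_p^\times$ is a disjoint union of dilates $yU$ of a set $U$ with $\kappa$ elements. Then
\begin{equation}\label{sk}
S(f,\chi)=\sum_y\chi(y)\sum_{t\in U}\chi(t)\,e\Big(\frac1p\sum_ka_ky^kt^k\Big),
\end{equation}
where $y$ takes about $p/\kappa$ values. Let $K$ be a number field of degree $n$ with a ring homomorphism $\OO_K\to\F_p$, and let $U$ be the image of a set of units. Every power $t^k$, positive or negative, is then an integer combination of the same $n$ residues, namely the images of a basis of $\OO_K$. So the inner sum in \eqref{sk} is a value of a single Laurent polynomial in $m=2dn$ variables. Only the point of evaluation depends on $y$.

Take $K$ totally real with bounded root discriminant. There are at least $(cY)^{n-1}$ units whose conjugates all lie between $2^{-Y}$ and $2^Y$ in absolute value. We show that, after a preparation costing $C(Y)^n$, a value of the polynomial costs $C_0^n$, where $C_0$ \emph{does not depend on $Y$}. If $Y$ is a large constant, we may take $\kappa=(2C_0)^n$, and \eqref{sk} costs about $C(Y)^n+p/2^n$. Choosing $n$ to be a small multiple of $\log p$ saves a power of $p$. The inner sums have mean square about $\kappa$, so a quantum computer needs only about $(p/\kappa)^{1/2}$ of them. A larger choice of $Y$ then gives Theorem \ref{quantum}.

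In general the dilates of $U$ do not tile $\F_p^\times$, so we tile with dilates of a small number of subsets of $U$. To evaluate the polynomial, we reduce by the Chinese remainder theorem to torsion points of some order $r$. Such a point lies on a one-parameter subgroup along which the polynomial has degree $O_Y(mr)$. That restriction is determined by about $mr^{-1/4}$ derivatives at the torsion points of order at most $r^{3/4}$. We iterate until the order is bounded, and then consult a table. Fewer than $m$ derivatives accumulate along the way, and this is why $C_0$ is independent of $Y$.

\section{Preliminaries}
Fix coprime integers $D_1,D_2$, each a product of twelve distinct primes congruent to $1$ modulo $4$, and put $D=D_1D_2$. Call a number field of degree $n$ \emph{good} if it is totally real and its discriminant $\Delta_K$ is at most $D^n$. For $x$ in a totally real field $K$ put $\|x\|=(\operatorname{Tr}x^2)^{1/2}$. The inequality of the means gives
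\begin{equation}\label{norm}
|N_{K/\Q}(x)|\le(\|x\|/\sqrt n)^n,
\end{equation}
so non-zero elements of $\OO_K$ have length at least $\sqrt n$. A \emph{presentation} of $K$ is an LLL-reduced basis $\omega_1,\dots,\omega_n$ of $\OO_K$ together with its multiplication table. For a good field, $\prod\|\omega_j\|\le2^{n^2/4}D^{n/2}$ by \cite{LLL}, so a presentation has $n^{O(1)}$ bits.

\begin{lemma}[Golod--Shafarevich]\label{GS}
Let $F$ be a real quadratic field and $\mathcal S$ a set of two prime ideals of $F$. Suppose that the class group of $F$ modulo the classes of $\mathcal S$ has $2$-rank at least $7$. Then $F$ has an infinite, totally real, unramified Galois pro-$2$ extension in which the primes of $\mathcal S$ split completely.
\end{lemma}
\begin{proof}
See \cite[\S2]{Sc}. The rank required is $2+2\sqrt{\rho+1}$, where $\rho=4$ is the dimension of the group of $\mathcal S$-units modulo squares.
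\end{proof}

\begin{lemma}\label{reg}
A good field of degree $n\ge2$ has regulator $R_K\le(2D\log D)^{n-1}$.
\end{lemma}
\begin{proof}
By \cite{Lo}, the residue of $\zeta_K$ at $1$ is at most $(\mathrm e\log\Delta_K/(2n-2))^{n-1}$. By the class number formula this residue is at least $2^{n-1}R_K\Delta_K^{-1/2}$.
\end{proof}

\begin{lemma}\label{cvp}
Let $\Lambda$ be a lattice of rank $n$, given by a rational Gram matrix.
\begin{enumerate}
\item[(i)] A point of $\Lambda$ closest to a given point of $\Lambda\otimes\Q$ can be found deterministically in time $2^{O(n)}$ times a polynomial in the length of the input.
\item[(ii)] If all non-zero vectors of $\Lambda$ have length at least $\lambda$, then every point of $\Lambda\otimes\R$ lies within $n/(2\lambda)$ of the dual lattice.
\end{enumerate}
\end{lemma}
\begin{proof}
See \cite{MV} for (i) and \cite[Theorem 2.2]{Ba} for (ii). To pass from a Gram matrix to a rational basis, diagonalize over $\Q$ and use binary expansions to write each diagonal entry as a sum of polynomially many rational squares.
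\end{proof}

We use Lemma \ref{cvp} in the following form.

\begin{lemma}\label{lat}
Let $K$ be a good field of degree $n$ with a presentation, and write $x=\sum x_j\omega_j$ for $x\in\OO_K$.
\begin{enumerate}
\item[(i)] We have $|x_j|\le3^n\|x\|/\sqrt n$.
\item[(ii)] For an integer $Z\ge1$, at most $(2Z+1)^n$ elements satisfy $\|x\|\le Z\sqrt n$. They can be listed in time $(2Z)^{O(n)}$.
\item[(iii)] Given $r\ge1$ and an integer vector $u\in[0,r)^n$, one can find in time $2^{O(n)}(\log 3r)^{O(1)}$ a vector $u'\equiv u\pmod r$ such that $|\sum u'_jx_j|\le\frac12r\sqrt n\|x\|$ for all $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Gram--Schmidt vectors of an LLL-reduced basis have length at least $2^{-n/2}\|\omega_1\|$, and the Gram--Schmidt coefficients satisfy $|\mu_{lj}|\le1/2$. Hence
\[
\Big|x_j+\sum_{l>j}\mu_{lj}x_l\Big|\le2^{n/2}\|x\|/\sqrt n .
\]
Back substitution loses a factor at most $(3/2)^n$, which proves (i).

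An element as in (ii) is the unique shortest vector in its class modulo $2Z+1$, because every other vector in the class has length at least $(Z+1)\sqrt n$. Apply Lemma \ref{cvp}(i) to each class.

For (iii), regard $u$ as a vector of the dual lattice $\OO_K^\vee$, written in the dual basis, and subtract a closest point of $r\OO_K^\vee$. By Lemma \ref{cvp}(ii) the difference has length at most $r\sqrt n/2$.
\end{proof}

\begin{lemma}\label{order}
Given a presentation of a totally real field $K$ and $\beta\in\OO_K$, one can decide in polynomial time whether $K(\sqrt\beta)$ is a totally real quadratic extension of $K$. If it is, and the factorization of the discriminant of $\OO_K[\sqrt\beta]$ is given, then a presentation of $K(\sqrt\beta)$ can be found in polynomial time.
\end{lemma}
\begin{proof}
See \cite[\S\S3--4]{Le} and \cite{LLL}.
\end{proof}

The last two lemmas are needed only for Theorem \ref{quantum}.

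\begin{lemma}[Weil]\label{weil}
If $p>d$ and $f\neq0$ is as in \eqref{f}, then $|S(f,\chi)|\le2d\sqrt p$ for every $\chi$.
\end{lemma}
\begin{proof}
See \cite{W}.
\end{proof}

\begin{lemma}[Montanaro]\label{mean}
Suppose that measuring the output of a quantum circuit gives a real random variable of variance at most $\sigma^2$, and let $0<\eta\le\sigma/4$. Then its mean can be estimated to within $\eta$, with probability at least $0.99$, by $O((\sigma/\eta)\log^2(\sigma/\eta))$ applications of the circuit and its inverse.
\end{lemma}
\begin{proof}
See \cite[\S2]{Mo}. The success probability is raised by taking a median.
\end{proof}

\section{The set up}\label{setup}
From now on implied constants may depend on $d$, exponents written $O(1)$ are absolute, and $p$ is large in terms of $d$. A discrete logarithm to the base $g$ costs $p^{1/2}(\log p)^{O(1)}$ by baby steps and giant steps. It is cheaper on a quantum computer, so we count discrete logarithms separately. The algorithm rests on two results.

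\begin{theorem}\label{units}
There is an absolute constant $c_0>0$ such that, for all positive integers $d,Y$, the following holds with some $C_1=C_1(d,Y)$. Let $n\ge2$ be a power of two and $p>C_1^n$. Then one can find a presentation of a good field $K$ of degree $n$, a ring homomorphism $\phi:\OO_K\to\F_p$, and a set $U$ of at least $(c_0Y)^{n-1}$ units, such that for $0<|k|\le d$
\begin{equation}\label{small}
\|t^k\|\le2^{dY}\sqrt n\quad(t\in U),\qquad\text{and}\qquad t\mapsto\phi(t)^k\ \text{ is injective on }U.
\end{equation}
This takes time $O(C_1^n(\log p)^{O(1)})$ and at most $C_1^n$ discrete logarithms.
\end{theorem}
\begin{proof}
See Section \ref{pfunits}.
\end{proof}

Let $\Gamma\ge1$ be an integer. Call a set $V\subset\Z^m$ \emph{$\Gamma$-admissible} if it has two properties. First, all coordinates of its elements are at most $H=3^m\Gamma$ in absolute value. Second, it comes with a \emph{reduction routine} which, given $r\ge1$ and an integer vector $u\in[0,r)^m$, finds in time $(2^mr)^{O(1)}$ a vector $u'$ with
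\begin{equation}\label{red}
u'\equiv u\pmod r,\qquad|\langle u',v\rangle|\le\Gamma mr\quad(v\in V).
\end{equation}

\begin{theorem}\label{eval}
Let $V\subset\Z^m$ be $\Gamma$-admissible, let $b\ge1$ be an integer, and let
\[
F(z)=\sum_{v\in V}\alpha_vz_1^{v_1}\cdots z_m^{v_m},\qquad\alpha_v\in\Z[i],\quad|\alpha_v|\le2^{b+1}.
\]
In time $|V|C_2^mb^{O(1)}$, where $C_2=C_2(\Gamma)$, one can build a table with the following property. For any $z_1,\dots,z_m\in2^{-b}\Z[i]$ with $0<|z_j|\le2$, the value $F(z)$ can be computed exactly from the table in time $O_\Gamma((2^mb)^{O(1)})$. The exponent in this bound does not depend on $\Gamma$.
\end{theorem}
\begin{proof}
See Section \ref{pfeval}.
\end{proof}

\subsection{The tiling}
Put $N=p-1$. We tile in the exponent, using the familiar greedy covering by translates.

\begin{lemma}\label{tile}
Let $T\subset[0,N)$ be a set of $\kappa$ integers, where $2\le\kappa\le p^{1/4}$. In time $(\kappa\log p)^{O(1)}$ one can find $M\le N$ and $O(\kappa^3\log p)$ pairs $(P_\nu,T_\nu)$ with the following properties. Each $P_\nu\subset(-N,N)$ is an arithmetic progression of difference $M$, each $T_\nu$ is a subset of $T$, addition is a bijection
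\[
\bigsqcup_\nu P_\nu\times T_\nu\longrightarrow[0,N)\cap\Z,
\]
and $\sum_\nu|P_\nu|\ll p\kappa^{-1}\log p$.
\end{lemma}
\begin{proof}
The product of the positive differences of elements of $T$ is at most $N^{\kappa^2}$. By Chebyshev's estimate some prime $M\ll\kappa^2\log p$ does not divide it. Then $T$ injects into $\Z/M\Z$, and $\kappa\le M\le N$.

On average, a translate of $T$ covers the proportion $\kappa/M$ of any given subset of $\Z/M\Z$. Repeatedly choose a translate $\rho+T$ which covers as many new classes as possible, and let $T^\rho$ consist of those $\tau\in T$ for which $\rho+\tau$ is new. All classes are covered after at most $(M/\kappa)(1+\log M)$ steps. Every integer is now uniquely of the form $x+\tau$ with $x\in\rho+M\Z$ and $\tau\in T^\rho$, for one of the chosen $\rho$.

For fixed $\rho$, the set $\{\tau\in T^\rho:0\le x+\tau<N\}$ is empty unless $|x|<N$. It is constant on each of at most $2\kappa+1$ subintervals of this range. Intersecting these subintervals with $\rho+M\Z$ gives the pairs. Each $\rho$ contributes at most $3N/M$ to $\sum|P_\nu|$, and the lemma follows.
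\end{proof}

\subsection{The inner sums}
Take $K,\phi,U$ from Theorem \ref{units}, and discard units until exactly $\kappa$ remain. The parameters $Y,n,\kappa$ are chosen below. Put
\[
\Gamma=2^{dY},\qquad m=2dn,\qquad b=B+3\lceil\log_2p\rceil .
\]
For $t\in U$ write $t^k=\sum_jv_{k,j}(t)\omega_j$, and let $v(t)\in\Z^m$ be the vector of the $v_{k,j}(t)$ with $0<|k|\le d$. By \eqref{small} and Lemma \ref{lat}(i), its coordinates are at most $3^n\Gamma$ in absolute value. Applying Lemma \ref{lat}(iii) to each of the $2d$ blocks of coordinates gives \eqref{red}. Hence every subset of $v(U)$ is $\Gamma$-admissible.

Let $T$ be the set of discrete logarithms of the elements of $\phi(U)$, and let $t_\tau\in U$ be the unit with $\phi(t_\tau)=g^\tau$. By Lemma \ref{tile},
\begin{equation}\label{split}
S(f,\chi)=\sum_\nu\sum_{x\in P_\nu}G(\nu,x),\qquad
G(\nu,x)=\chi(g^x)\sum_{\tau\in T_\nu}\chi(g^\tau)\,e\left(\frac{f(g^{x+\tau})}p\right).
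\end{equation}
Since $\phi$ is a ring homomorphism, we have
\[
f(g^{x+\tau})=\langle\theta(x),v(t_\tau)\rangle,\qquad\text{where}\quad\theta_{k,j}(x)=a_kg^{kx}\phi(\omega_j)\in\F_p.
\]
Choose Gaussian integers $\alpha_\tau$ within distance $1$ of $2^b\chi(g^\tau)$. For each $\nu$, build the table of Theorem \ref{eval} for
\[
F_\nu(z)=\sum_{\tau\in T_\nu}\alpha_\tau z^{v(t_\tau)}.
\]
Given $x\in P_\nu$, choose $z_{k,j}\in2^{-b}\Z[i]$ within $2^{-b}$ of $e(\theta_{k,j}(x)/p)$. Let $\widetilde G(\nu,x)\in2^{-b}\Z[i]$ be an approximation of $2^{-b}\chi(g^x)F_\nu(z)$ to within $2^{-b}$.

Our parameters will satisfy $4mH\le p$. Then $z^{v(t_\tau)}$ differs from $e(f(g^{x+\tau})/p)$ by at most $\exp(2mH2^{-b})-1\le p2^{-b}$. There are $N$ terms in \eqref{split} altogether, so for large $p$
\begin{equation}\label{err}
\sum_\nu\sum_{x\in P_\nu}|\widetilde G(\nu,x)-G(\nu,x)|\le2^{-B},
\end{equation}
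the left side being $O(p^22^{-b})$.

\subsection{The parameters}
By Theorem \ref{eval} there is an absolute integer $c\ge1$ such that one value $\widetilde G(\nu,x)$ costs $O_\Gamma((2^mb)^c)$. A computation that reads a fixed table can be turned into a reversible circuit with table look-ups, at polynomial overhead. So after enlarging $c$ we may assume that the same bound holds for such a circuit. Now put
\[
A=2^{4dc+2},\qquad\kappa=A^n,\qquad Y=\lceil A^2/c_0\rceil .
\]
This is not circular, because $c$ is independent of $Y$. We have $(c_0Y)^{n-1}\ge A^n$, so there are enough units. Also $\Gamma$ now depends only on $d$, and the cost of one value $\widetilde G(\nu,x)$ is
\begin{equation}\label{one}
\ll 2^{2dcn}b^c=\kappa^{1/2}2^{-n}b^c.
\end{equation}

The preparation consists of finding $K,\phi,U,T$, the tiling and the tables. It takes time $O(C^nb^{O(1)})$ and $O(C^n)$ discrete logarithms, for some $C=C(d)\ge\max(C_1,A^5)$. Let $n$ be the largest power of two with $C^n\le p^{1/4}$. For large $p$ we have $n\ge2$, and
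\begin{equation}\label{par}
\kappa^5\le C^n\le p^{1/4},\qquad2^n>p^{\delta_0},\qquad\delta_0=\frac{\log2}{8\log C}\le\frac18.
\end{equation}
Finally $mH\ll4^m\le\kappa$, so $4mH\le p$ as promised.

\begin{proof}[Proof of Theorem \ref{main}]
Make the preparation and add up all the $\widetilde G(\nu,x)$. By \eqref{split} and \eqref{err} the result has the required accuracy. By Lemma \ref{tile}, \eqref{one} and \eqref{par}, the time taken is
\[
\ll\big(p^{3/4}+p\,\kappa^{-1/2}2^{-n}\big)b^{O(1)}\ll p^{1-\delta_0}b^{O(1)}.
\]
The theorem follows with $\delta=\delta_0/2$.
\end{proof}

\section{Incomplete sums}
We smooth the two cutoffs and treat the points near the edges of the box one at a time.

\begin{proof}[Proof of Theorem \ref{box}]
If $B\ge p^{1/2}$, direct summation is fast enough. Otherwise put $\delta_1=\delta_0/2$, $R=\lceil p^{\delta_1/5}\rceil$ and $L=bR^2$, where $b=B+3\lceil\log_2p\rceil$ as before. Then $L<p$. The function
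\[
k(u)=\frac{\cos^{2L}(\pi u/p)}{\sum_{w\bmod p}\cos^{2L}(\pi w/p)}=\frac1p\sum_{|h|\le L}\binom{2L}{L+h}\binom{2L}{L}^{-1}e\left(\frac{hu}p\right)
\]
is a probability distribution on $\F_p$. Since $\cos y\le\exp(-y^2/2)$ on $[0,\pi/2]$, we have $k(u)\le2^{-b}$ for $p/R<|u|\le p/2$.

Put $W_I(x)=\sum_{y\in I}k(x-y)$, and let $\partial I$ be the set of residues within distance $p/R$ of an end point of $I$. Then $0\le W_I\le1$, and $|W_I-1_I|\le p2^{-b}$ outside $\partial I$. Define $W_J$ and $\partial J$ in the same way. Up to an error $O(p^22^{-b})$, the sum in the theorem equals
\begin{multline*}
\sum_{x\in\F_p^\times}W_I(x)W_J(a/x)\chi(x)e(f(x)/p)\\
+\sum_{\substack{x\in\F_p^\times\\x\in\partial I\text{ or }a/x\in\partial J}}\big(1_I(x)1_J(a/x)-W_I(x)W_J(a/x)\big)\chi(x)e(f(x)/p).
\end{multline*}

The first sum is a linear combination of the $(2L+1)^2$ sums $S(f+h_1x+ah_2x^{-1},\chi)$ with $|h_1|,|h_2|\le L$. The coefficients have modulus at most $1$ and are given by binomial coefficients and geometric series. By Theorem \ref{main}, all these sums can be computed to within $2^{-b}$ in total time $R^4p^{1-\delta_1}b^{O(1)}$.

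The second sum has $O(p/R)$ terms, which we can list. We tabulate $W_I$ on each of the two intervals that make up $\partial I$. The first value comes from the Fourier expansion. If $I=\{y_0,\dots,y_1\}$, the others follow from
\[
W_I(x+1)-W_I(x)=k(x+1-y_0)-k(x-y_1)
\]
at a cost of $b^{O(1)}$ each. We do the same for $J$. Outside $\partial I$ and $\partial J$ we replace $W_I$ and $W_J$ by $1_I$ and $1_J$, with an admissible error.

The total time is $O(p^{1-\delta_1/5}b^{O(1)})$, which proves the first assertion. For the second, take $f=0$, $\chi$ trivial and $B=2$, and round to the nearest integer. A primitive root can be found in time $p^{1/2+o(1)}$ by factoring $p-1$ and using Vinogradov's bound for the least primitive root.
\end{proof}

\section{The second moment and the quantum algorithm}
We keep the notation of Section \ref{setup}. The inner sums have square root cancellation on average.

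\begin{lemma}\label{second}
If $f\ne0$, then $\sum_\nu\sum_{x\in P_\nu}|G(\nu,x)|^2\ll p$.
\end{lemma}
\begin{proof}
Open the square. The diagonal contributes $\sum_\nu|P_\nu||T_\nu|=N$. For $\tau\ne\tau'$ put
\[
f_1(y)=f(g^\tau y)-f(g^{\tau'}y)=\sum_ka_k\big(\phi(t_\tau)^k-\phi(t_{\tau'})^k\big)y^k.
\]
This is non-zero by \eqref{small}. The function $x\mapsto e(f_1(g^x)/p)$ has period $N$, and its Fourier coefficients are $O(\sqrt p/N)$ by Lemma \ref{weil}. Put $M_0=\gcd(M,N)$. As $h$ runs modulo $N$, the residue $hM$ runs $M_0$ times through the multiples of $M_0$. Since $|P_\nu|\le3N/M$, we obtain
\[
\sum_{x\in P_\nu}e\left(\frac{f_1(g^x)}p\right)\ll\frac{\sqrt p}N\sum_{h\bmod N}\Big|\sum_{x\in P_\nu}e\left(\frac{hx}N\right)\Big|\ll\frac{M_0\sqrt p}N\Big(|P_\nu|+\frac{N\log p}{M_0}\Big)\ll\sqrt p\log p.
\]
There are $O(\kappa^5\log p)$ triples $(\nu,\tau,\tau')$. By \eqref{par} the off-diagonal terms contribute $O(p^{3/4}\log^2p)$.
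\end{proof}

\begin{proof}[Proof of Theorem \ref{quantum}]
Take $B=1$ and make the preparation of Section \ref{setup}, computing discrete logarithms by Shor's algorithm \cite{Shor}. Each of them can be checked, and the algorithm repeated if necessary. So with probability at least $0.99$ the preparation is completed in time $p^{1/4}(\log p)^{O(1)}$.

Number the pairs $(\nu,x)$ consecutively. A pair can be recovered from its number by binary search among the partial sums of the $|P_\nu|$. Pad the list of values $\widetilde G(\nu,x)$ with zeros until its length $X$ is the next power of two, so that $X\ll p\kappa^{-1}\log p$. A circuit of the size \eqref{one}, up to a power of $\log p$, outputs a uniformly random entry of this list. By \eqref{err} and Lemma \ref{second}, the real and imaginary parts of that entry have variance at most $\sigma^2\asymp p/X$.

Put $\delta=\delta_0/3$ and apply Lemma \ref{mean} to both parts, with $\eta=p^{1/2-\delta}/(4X)$. On multiplying by $X$ and using \eqref{err}, we obtain $S(f,\chi)$ to within $p^{1/2-\delta}$. Since $\sigma/\eta\ll p^\delta X^{1/2}$, the time taken is
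\[
\ll p^{1/2+\delta}\kappa^{-1/2}\cdot\kappa^{1/2}2^{-n}(\log p)^{O(1)}\ll p^{1/2-2\delta}(\log p)^{O(1)}.\qedhere
\]
\end{proof}

Theorems \ref{units} and \ref{eval} are proved in the two sections that follow.

\section{Proof of Theorem \ref{units}}\label{pfunits}
We take $C_1\ge\max(4D^4,2^{dY+1})$. In particular $p\nmid2D$.

\subsection{A tower in which $p$ splits}
At least one of $D_1,D_2,D_1D_2$ is a square modulo $p$. So $p$ splits in a real quadratic field $K_1$ whose discriminant is one of these three numbers. By genus theory the class group of $K_1$ has $2$-rank at least $10$. Its quotient by the two primes above $p$ has $2$-rank at least $8$, so Lemma \ref{GS} applies. An infinite pro-$2$ group has an infinite descending chain of open subgroups, each of index two in the one before. We obtain totally real fields
\[
\Q=K_0\subset K_1\subset K_2\subset\cdots,\qquad[K_j:\Q]=2^j,
\]
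in which $p$ splits completely. For $j\ge1$ they all have the root discriminant of $K_1$, so they are good.

\subsection{Finding a field}
The next lemma confines each step of the tower to a short list.

\begin{lemma}\label{beta}
Let $L/K$ be a quadratic extension of good fields, and let $l=[K:\Q]$. Then $L=K(\sqrt\beta)$ for some $\beta\in\OO_K$ with $\|\beta\|\le D^2\sqrt l$.
\end{lemma}
\begin{proof}
Let $\sigma',\sigma''$ be the two extensions to $L$ of an embedding $\sigma:K\to\R$. The map
\[
x\longmapsto\big((\sigma'x)_\sigma,\ (\sigma'x-\sigma''x)_\sigma\big)
\]
takes $\OO_L$ to a lattice of covolume $\Delta_L^{1/2}$ in $\R^l\times\R^l$. This lattice meets $\R^l\times\{0\}$ in the image of $\OO_K$, which has covolume $\Delta_K^{1/2}\ge1$. Its projection to the second factor is therefore a lattice of covolume at most $D^l$. By Minkowski's theorem the projection has a non-zero point in $[-D,D]^l$. Let $x\in\OO_L$ be a preimage of this point and $\bar x$ its conjugate over $K$. Then $\beta=(x-\bar x)^2$ has the required properties.
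\end{proof}

We build lists $\mathcal L_j$ of pairs $(K,\phi)$, where $K$ is a good field of degree $l=2^j$ with a presentation and $\phi:\OO_K\to\F_p$ is a ring homomorphism. The list $\mathcal L_0$ consists of $\Q$ with reduction modulo $p$. Suppose that $l<n$. For each $(K,\phi)\in\mathcal L_j$, we use Lemma \ref{lat}(ii) to run through the $\beta\in\OO_K$ with $\|\beta\|\le D^2\sqrt l$. We keep those for which $L=K(\sqrt\beta)$ is a totally real quadratic extension and $\phi(\beta)$ is a square.

By \eqref{norm}, the discriminant of $\OO_K[\sqrt\beta]$ is
\[
\Delta_K^2\,|N_{K/\Q}(4\beta)|\le(4D^4)^l<p.
\]
We factor it by trial division and find a presentation of $L$ by Lemma \ref{order}. One discrete logarithm gives a square root of $\phi(\beta)$, and hence an extension of $\phi$ to $\OO_K[\sqrt\beta]$. The index of this order in $\OO_L$ is prime to $p$, so $\phi$ extends further to $\OO_L$. If $L$ is good, we enter the resulting pair in $\mathcal L_{j+1}$.

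Each list $\mathcal L_j$ contains a copy of $K_j$. Indeed, suppose that $(K_j,\phi)\in\mathcal L_j$, and write $K_{j+1}=K_j(\sqrt\beta)$ as in Lemma \ref{beta}. Since $p$ splits completely in $K_{j+1}$, the residue $\phi(\beta)$ is a square. So $K_{j+1}$ is entered in $\mathcal L_{j+1}$.

We have $|\mathcal L_{j+1}|\le(2D^2+1)^{2^j}|\mathcal L_j|$. The whole search up to degree $n$ therefore takes time $2^{O(n)}(\log p)^{O(1)}$ and $2^{O(n)}$ discrete logarithms. Let $(K,\phi)$ be any member of the last list.

\subsection{The units}
The count below is of the same kind as in \cite{BSSZ}. The map $t\mapsto(\log|\sigma t|)_\sigma$ identifies $\OO_K^\times/\{\pm1\}$ with a lattice of covolume $\sqrt nR_K$ in the hyperplane of $\R^n$ where the coordinates sum to zero. The cube $[0,Y\log2]^n$ has width $\sqrt n\,Y\log2$ in the direction normal to this hyperplane. So it has a parallel section of volume at least $(Y\log2)^{n-1}/\sqrt n$. By averaging, some translate of that section contains at least
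\[
\frac{(Y\log2)^{n-1}}{nR_K}\ge(c_0Y)^{n-1},\qquad c_0=\frac{\log2}{4D\log D},
\]
lattice points. Here we used Lemma \ref{reg} and $n\le2^{n-1}$. Subtracting one of these points from all of them, we find as many units, distinct up to sign, with $2^{-Y}\le|\sigma t|\le2^Y$ for every $\sigma$. They satisfy the inequalities in \eqref{small}.

The algorithm lists all $t\in\OO_K$ with $\|t\|\le2^{dY}\sqrt n$, by Lemma \ref{lat}(ii). It keeps those of norm $\pm1$ which satisfy the inequalities in \eqref{small}, and forms $U$ by choosing one from each pair $\pm t$. This is within the stated time if $C_1$ is large enough.

Finally let $t,t'\in U$ be distinct and $0<|k|\le d$. The only roots of unity in $K$ are $\pm1$, so $t^k\ne t'^k$. By \eqref{norm},
\[
0<|N_{K/\Q}(t^k-t'^k)|\le2^{(dY+1)n}<p.
\]
Every element of the kernel of $\phi$ has norm divisible by $p$. Hence $\phi(t)^k\ne\phi(t')^k$, and Theorem \ref{units} is proved.\qed

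\section{Proof of Theorem \ref{eval}}\label{pfeval}
We start with an interpolation lemma in one variable.

\begin{lemma}\label{hermite}
Let $X,\rho,s$ be positive integers with $s\rho^2>8X$. A complex function $\xi$ on $[-X,X]\cap\Z$ is determined by the numbers
\[
\sum_{x\equiv a\ (\mathrm{mod}\ \ell)}x^j\xi(x)\qquad(1\le\ell\le\rho,\quad a\bmod\ell,\quad0\le j<s).
\]
\end{lemma}
\begin{proof}
Suppose that all these numbers vanish, and put $P(w)=\sum\xi(x)w^x$. Then $(w\,d/dw)^jP$ vanishes at every root of unity of order at most $\rho$, for each $j<s$. So $P$ has a zero of multiplicity at least $s$ at each such point. At least half of the pairs of integers in $[1,\rho]^2$ are coprime, so there are at least $\rho^2/4$ such roots of unity. The polynomial $w^XP(w)$ has degree at most $2X<s\rho^2/4$, and therefore vanishes identically.
\end{proof}

For $Q\in\Z[v_1,\dots,v_m]$, $r\ge1$ and $u\in(\Z/r\Z)^m$, define the vector
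\[
h(Q,u,r)=\Big(\sum_{\substack{v\in V\\ \langle u,v\rangle\equiv a\ (\mathrm{mod}\ r)}}\alpha_vQ(v)\Big)_{a\bmod r}.
\]
Put $r_0=(32\Gamma)^4$. Our table consists of the vectors $h(Q,u,r)$ for all $r\le r_0$, all $u$, and all monomials $Q$ of degree at most $m$. There are $\binom{2m}m\le4^m$ such monomials. So the table has at most $4^mr_0^{m+2}$ entries, and direct summation builds it in the time stated in the theorem. Since $|V|\le(2H+1)^m$, each entry has $O_\Gamma(m^2+b)$ bits.

\begin{lemma}\label{hist}
With this table, any vector $h(1,u,r)$ can be computed in time $O_\Gamma((2^mrb)^{O(1)})$, with an exponent independent of $\Gamma$.
\end{lemma}
\begin{proof}
We compute $h(Q,u,r)$ recursively, where $Q$ is given as a product of linear forms. If $r\le r_0$, we expand $Q$ into monomials and read the table. We check below that $\deg Q\le m$ whenever this happens.

If $r>r_0$, we find $u'$ as in \eqref{red} and put
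\[
X=\Gamma mr,\qquad\rho=\lfloor r^{3/4}\rfloor,\qquad s=\lceil mr^{-1/4}\rceil,\qquad
\xi(x)=\sum_{\substack{v\in V\\ \langle u',v\rangle=x}}\alpha_vQ(v).
\]
Then $\xi$ is supported in $[-X,X]$, and $s\rho^2\ge mr^{5/4}/4>8X$. The numbers in Lemma \ref{hermite} are exactly the entries of the vectors
\begin{equation}\label{calls}
h\big(Q\cdot\langle u',\cdot\rangle^j,\ u'\bmod\ell,\ \ell\big)\qquad(\ell\le\rho,\quad0\le j<s).
\end{equation}
We compute these recursively and solve the resulting linear system for $\xi$, in exact arithmetic. Summing $\xi$ over residue classes modulo $r$ gives $h(Q,u,r)$.

\emph{The degree.} Follow one branch of the recursion, starting from $Q=1$. Let $r_1>\dots>r_E$ be the moduli on it that exceed $r_0$. Then $r_{l+1}\le r_l^{3/4}\le r_l/32$. The step at $r_l$ raises the degree by less than $mr_l^{-1/4}$. So the final degree is at most
\[
m\sum_{l=1}^Er_l^{-1/4}\le2mr_0^{-1/4}\le m.
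\]

\emph{The number of calls.} A call with modulus $r$ makes at most $mr^{3/4}$ calls \eqref{calls}, each with modulus at most $r^{3/4}$. By induction on $E$, a recursion of depth at most $E$ starting at $r$ has at most $(2m)^Er^3$ calls. We may take $E\ll\log\log(r+15)$. Then
\[
E\log2m\le\tfrac12E^2+\tfrac12(\log2m)^2\le\log(2^mr)+O(1),
\]
so there are $O(2^mr^4)$ calls.

\emph{The cost of a call.} Each $u'$ has $(2^mr)^{O(1)}$ bits, because it is computed in that time, and $Q$ has at most $m$ factors. So the coefficients of $Q$ and the values of $\xi$ have $O_\Gamma((2^mrb)^{O(1)})$ bits. A final call handles at most $4^m$ monomials. Any other call runs the reduction routine once and solves a system of at most $s\rho^2\le mr^2$ equations in $2X+1$ unknowns. The coefficients of this system are integers bounded by $X^m$. Exact Gaussian elimination takes polynomial time, and the lemma follows.
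\end{proof}

We can now evaluate $F$ at the given point. Write $z_j=2^{-b}w_j$, where $w_j\in\Z[i]$ and $0<|w_j|\le2^{b+1}$. The number
\[
\Phi=F(z)\prod_{j=1}^m(2^bw_j)^H=\sum_{v\in V}\alpha_v\prod_{j=1}^mw_j^{H+v_j}2^{b(H-v_j)}
\]
is a Gaussian integer, and
\[
|\Phi|\le\Phi_0:=(2H+1)^m\,2^{(b+1)(2mH+1)}.
\]
Consider the rational primes $q\equiv3\pmod4$, which remain prime in $\Z[i]$. The product of those that divide some $w_j$ is at most $2^{(b+1)m}$. By the prime number theorem in progressions, the remaining ones up to some bound $q_0\ll bmH$ have product greater than $2\Phi_0$.

Let $q$ be one of these primes. Each $z_j$ has a non-zero image in the field $\Z[i]/q\Z[i]$. By exhaustive search we find a generator $\gamma$ of its multiplicative group, and exponents $u_j$ with $z_j\equiv\gamma^{u_j}$. With $r=q^2-1$ we have
\[
F(z)\equiv\sum_{a\bmod r}h(1,u,r)_a\,\gamma^a\pmod q.
\]
Since $q\le q_0\ll_\Gamma4^mb$, Lemma \ref{hist} gives $\Phi$ modulo $q$ in time $O_\Gamma((2^mb)^{O(1)})$. There are at most $q_0$ primes to treat. The Chinese remainder theorem then gives the real and imaginary parts of $\Phi$, and hence $F(z)$. This completes the proof of Theorem \ref{eval}.\qed

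\begin{thebibliography}{99}
\bibitem{A} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, arXiv:2605.20695.
\bibitem{Ba} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993), 625--635.
\bibitem{BGGKU} V. Bhargava, S. Ghosh, Z. Guo, M. Kumar and C. Umans, \emph{Fast multivariate multipoint evaluation over all finite fields}, Proc. 63rd IEEE FOCS, 2022.
\bibitem{BGKM} V. Bhargava, S. Ghosh, M. Kumar and C. K. Mohapatra, \emph{Fast, algebraic multivariate multipoint evaluation in small characteristic and applications}, Proc. 54th ACM STOC, 2022.
\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.
\bibitem{Br} P. Bruin, \emph{On quantum computation of Kloosterman sums}, arXiv:1807.03600.
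\bibitem{C} A. M. Childs, \emph{On the relationship between continuous- and discrete-time quantum walk}, Comm. Math. Phys. 294 (2010), 581--603.
\bibitem{CSV} A. M. Childs, L. J. Schulman and U. V. Vazirani, \emph{Quantum algorithms for hidden nonlinear structures}, Proc. 48th IEEE FOCS, 2007.
\bibitem{vDS} W. van Dam and G. Seroussi, \emph{Efficient quantum algorithms for estimating Gauss sums}, arXiv:quant-ph/0207131.
\bibitem{H} G. A. Hiary, \emph{A nearly-optimal method to compute the truncated theta function, its derivatives, and integrals}, Ann. of Math. 174 (2011), 859--889.
\bibitem{KU} K. S. Kedlaya and C. Umans, \emph{Fast polynomial factorization and modular composition}, SIAM J. Comput. 40 (2011), 1767--1802.
\bibitem{LW} A. G. B. Lauder and D. Wan, \emph{Counting points on varieties over finite fields of small characteristic}, in: Algorithmic Number Theory, MSRI Publ. 44, 2008, 579--612.
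\bibitem{LLL} A. K. Lenstra, H. W. Lenstra, Jr. and L. Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. 261 (1982), 515--534.
\bibitem{Le} H. W. Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. 26 (1992), 211--244.
\bibitem{Lo} S. Louboutin, \emph{Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers}, J. Number Theory 85 (2000), 263--282.
\bibitem{MV} D. Micciancio and P. Voulgaris, \emph{A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations}, SIAM J. Comput. 42 (2013), 1364--1391.
\bibitem{Mo} A. Montanaro, \emph{Quantum speedup of Monte Carlo methods}, Proc. R. Soc. A 471 (2015), 20150301.
\bibitem{Sc} R. Schoof, \emph{Infinite class field towers of quadratic fields}, J. Reine Angew. Math. 372 (1986), 209--220.
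\bibitem{Shor} P. W. Shor, \emph{Polynomial-time algorithms for prime factorization and discrete logarithms on a quantum computer}, SIAM J. Comput. 26 (1997), 1484--1509.
\bibitem{Sh} I. E. Shparlinski, \emph{Open problems on exponential and character sums}, in: Number Theory: Dreaming in Dreams, World Scientific, 2010, 222--242.
\bibitem{W} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 204--207.
\end{thebibliography}
\end{document}
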